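# Mixing of random reversible circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the permutation of $\{0,1\}^n$ computed by a random reversible circuit, each gate of which adds a random Boolean function of two bits to a third. We show that approximate $k$-wise independence is reached after $(\frac23+o(1))\,nk/\log_2 n$ gates, with cutoff, for all $k$ between a power of $\log n$ and $\exp(n^{o(1)})$. The order $nk/\log n$ remains correct up to $k=\exp(n^c)$. The proof finds linear structure inside the circuit, building on the analysis of the upper triangular matrix walk by Peres and Sly.

## 1. Introduction

For distinct *wires* $i,j,l\in\{1,\dots,n\}$ and a function $h:\mathbb F_2^2\to\mathbb F_2$, the *gate* $(i,j,l,h)$ is the permutation of $\mathbb F_2^n$ which adds $h(x_j,x_l)$ to $x_i$. Its *target* is $i$ and its *controls* are $j$ and $l$. The circuit walk is the Markov chain on $k$-tuples of distinct strings in $\mathbb F_2^n$ which at each step applies one uniformly chosen gate to all $k$ strings. Its total variation mixing time $t_{\rm mix}(\varepsilon)$ is the number of random gates needed to produce an $\varepsilon$-approximately $k$-wise independent permutation. The problem of finding this number goes back to Gowers [6] and was taken up in [8, 2, 7]. Our main result determines it asymptotically in a range that includes $k=n^a$ for every $a>0$.

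**Theorem 1.** *There is an absolute constant $C$ such that, if $(\log n)^C\le k\le \exp(n^{o(1)})$, then for every fixed $0<\varepsilon<1$,*
$$t_{\rm mix}(\varepsilon)=\Big(\frac23+o(1)\Big)\frac{nk}{\log_2 n}.$$

In particular the walk has cutoff. Since there are fewer than $16n^3$ gates, any distribution on circuits needs $(\frac13-o(1))nk/\log_2 n$ of them. So uniformly random circuits are within a factor $2+o(1)$ of the best possible.

### 1.1. Background

Random reversible circuits have been studied as a model for block ciphers. Write $\tilde O$ for bounds that hide powers of $\log n$ and $\log k$. Gowers [6] proved a bound polynomial in $n$ and $k$ using canonical paths. Hoory, Magen, Myers and Rackoff [8] lowered it to $\tilde O(n^3k^3)$, and Brodsky and Hoory [2] obtained $\tilde O(n^2k^2)$ by comparison.

Linear dependence on $k$ came much later. For gates drawn from all permutations of three bits, Chen, Haah, Haferkamp, Liu, Metger and Tan [3] proved a spectral gap $\Omega(n^{-3})$ for all $k$, and a mixing bound $\tilde O(n^2k)$ for $k=O(2^{n/6.1})$. The best previous bound for our walk is due to Gretta, He and Pelecanos [7], who used log-Sobolev inequalities to prove $\tilde O(nk)$ for $k\le 2^{n/50}$. This left the order of the mixing time open. When $k=\exp(n^c)$ the hidden factor is a power of $n$, and our method removes it there too.

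**Theorem 2.** *There are absolute constants $C,c>0$ such that, if $(\log n)^C\le k\le\exp(n^c)$, then $t_{\rm mix}(\varepsilon)=\Theta(nk/\log n)$ for every fixed $0<\varepsilon<1$.*

We do not determine the order outside this range.

Our starting point is an idea of Peres and Sly [11] for the upper triangular matrix walk. They freeze all moves except a commuting family, whose effect is then a random linear combination of vectors produced by a backward process. A union bound over dual vectors shows that these vectors span.

The trajectory of the circuit walk has no such expansion, so we apply the idea to a *probe*: a long run of commuting gates placed after a short random circuit. The entropy gained by the probe is a lower bound, per gate, for the entropy gained by the walk. When the probe is pulled back through the short circuit, it acts on certain wires by adding vectors in $\mathbb F_2^k$, and these vectors have small bias against every dual vector.

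We use this twice. While the walk is concentrated on a small set, a random coding argument recovers the probe from its output. Each gate then contributes its full $\frac32\log_2 n$ bits, so the entropy is nearly maximal at the time in Theorem 1 (see [1] for other chains with cutoff at such an entropic time). A spanning argument then removes the remaining deficit in negligible time.

### 1.2. Backward cones

The role of the backward process is played by the *cone* of a wire $\rho$ in a circuit. Scan the gates from last to first, starting with the set of wires $\{\rho\}$. Whenever a gate uses a wire of the current set, add that gate and its wires to the cone.

The cone is a *tree* if every added gate has one old wire and two new ones. We then say that the gate is *attached* to its old wire, and that its new wires *enter* at the time of the gate. The wire $\rho$ enters at the end of the circuit and has generation $0$. A gate attached to a wire of generation $r$ has generation $r+1$, as do its new wires.

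## 2. Preliminaries

Logarithms and entropies are in base $2$. Put
$$\Lambda=\log(nk),\qquad t_*=\frac{2nk}{3\log n}.$$
Throughout, $n\to\infty$ and
$$\Lambda^{C_0}\le\min(n,k)\tag{2.1}$$
for a sufficiently large absolute constant $C_0$. This follows from the hypotheses of either theorem. Our auxiliary parameters $M$, $w$ and $1/\delta$ are at most fixed powers of $\Lambda$, and (2.1) is used to make products of them small compared with $n$ and $k$. All estimates are uniform in the initial state.

We regard the state $X_t$ as an $n\times k$ matrix over $\mathbb F_2$ whose columns are the $k$ strings. Row $a$ of a matrix $X$ is $X(a)\in\mathbb F_2^k$. Products and Boolean functions of rows are taken coordinatewise, $\chi\cdot y$ is the inner product, and $|\chi|$ is the Hamming weight. The stationary law is within $k^22^{-n}=o(1)$ of the uniform law on all matrices. We write
$$H_t=H(X_t),\qquad \Delta_t=H_{t+1}-H_t\ge0,\qquad D_t=nk-H_t .$$

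Call a matrix *generic* if any two of its columns differ in at least $n/8$ places. Brodsky and Hoory [2], using work of Chung and Graham [5], showed that $t_{\rm mix}(\varepsilon)=O(n\log n\log(1/\varepsilon))$ when $k=2$ and $\varepsilon\le 1/4$. Taking $\varepsilon=(nk)^{-13}$ and a union bound over pairs of columns, we find $t_0=O(n\Lambda^2)$, with $t_0\ge n$, such that
$$\mathbb P(X_t\text{ is not generic})\le (nk)^{-10}\qquad(t\ge t_0).\tag{2.2}$$

A control of a gate is *essential* if $h$ depends on it. A uniform gate has $0$, $1$ or $2$ essential controls with probabilities $\frac2{16},\frac4{16},\frac{10}{16}$, so the mean is $\frac32$. A gate with $h(y,y')=y$ is an *addition*.

### 2.1. Commuting gates

Fix a random matrix $W$. For an independent random permutation $g$ of the set of matrices, put
$$G(g)=H(gW)-H(W)=I(g;gW)\ge0 .$$
If $g,g',W$ are independent and $g,g'$ always commute, then
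$$G(g)\le G(gg')\le G(g)+G(g').\tag{2.3}$$
The first inequality holds because applying $g'$ cannot lower entropy. For the second, data processing gives $G(gg')-G(g')=I(g;g'gW)\le I(g;gW)$. This is a form of an inequality of Kaimanovich and Vershik [10].

Fix disjoint sets of wires $A$ and $J$. A *probe* is a sequence of independent random gates $g_1,\dots,g_P$ with targets in $A$ and controls in $J$, whose functions $\mathbf h=(h_1,\dots,h_P)$ are independent of their wires. Such gates commute. Let $Z$ be a circuit of $m$ independent uniform gates and $\pi$ a uniform permutation of the wires. Take $X=X_t$, $Z$, $\pi$ and the probe to be independent, and set
$$X^\pi(a)=X(\pi(a)),\qquad Y=g_1\cdots g_P\,Z X^\pi .$$

**Proposition 2.1.** *The following hold for any initial law of the walk.*

*(a) If each $h_r$ is uniform, then $H(Y\mid Z,\pi,\mathbf h)\le H_{t+m}+P\Delta_{t+m}$.*

*(b) If each $g_r$ is an addition or has $h_r=0$, with equal probability, then $H(Y\mid Z,\pi)\le H_{t+m}+8P\Delta_{t+m}$.*

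*Proof.* Relabelling the wires gives $Y=(g_1'\cdots g_P'W)^\pi$, where $W$ has the law of $X_{t+m}$ and is independent of $\pi$ and the probe. Drop the conditioning on $Z$, and apply (2.3) conditionally on $\pi$, and also on $\mathbf h$ in case (a). Dropping the remaining conditioning in each term gives the upper bound $H(W)+\sum_rG(g_r')$.

In case (a) each $g_r'$ is a uniform gate, so $G(g_r')=\Delta_{t+m}$. In case (b) the law of a uniform gate is a mixture which gives weight $\frac18$ to the law of $g_r'$. Concavity of entropy then gives $G(g_r')\le8\Delta_{t+m}$. ∎

### 2.2. Cones of a short circuit

Let $M$ be a power of $2$ with $\Lambda^3\le M\le\Lambda^{O(1)}$. For a large absolute constant $C_1$ set
$$L=\lceil C_1\log M\rceil,\qquad w=\lceil e^{7L}\rceil,\qquad m=nL,\qquad r_*=\lceil\log(200\Lambda)\rceil .$$
Thus $M\le w\le M^{O(1)}$. Assume that $|A|+|J|\le n/w^3$, and call the elements of $A\cup J$ *roots*.

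Consider a cone in $Z$ which is a tree. An *input* of a wire $b$ is a gate attached to $b$ with target $b$. We define three families of properties recursively.

- A wire has *rank* $0$ if it has an input. It has rank $r+1$ if it has $16$ inputs whose two controls both have rank $r$.
- A wire is a *$0$-source* if it has rank $r_*$. It is an $(r+1)$-source if it has two inputs which are additions and whose first controls are $r$-sources.
- A wire is a *$0$-spreader* if it is the first control of an attached gate which is an addition or has $h=0$, and whose target has no attached gates. It is an $(r+1)$-spreader if it is the first control of two attached additions whose targets are $r$-spreaders.

Call a cone *small* if it has at most $w$ wires. A root is *good* if its cone is a small tree, shares no wire with the small cone of any other root, and the root is a $(\log M)$-spreader (if in $A$) or a $(\log M)$-source (if in $J$).

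**Proposition 2.2.** *Each root is good with probability $1-o(1)$.*

*Proof.* Scan two cones simultaneously. The gate at which they first meet uses a wire of each. While both are small, a given gate does so with probability $O(w^2/n^2)$. Summing over the $m$ gates and the other roots gives $O(L/w)=o(1)$.

It remains to consider a single cone. Place the gates at independent uniform times in $[0,L]$. Replacing $m$ by a Poisson variable of mean $m$ adds or removes $O(\sqrt m)$ gates on average, which affects a small cone with probability $O(w\sqrt m/n)=o(1)$.

In the Poisson model, while the cone is small, it can be coupled with error $O(Lw^2/n)=o(1)$ to the following branching process, run backwards in time. Each wire acquires attached gates at rate $1$ in each of its three possible roles, and each gate has a uniform function and two new wires. The expected number of wires is $e^{6L}$, so the process stays small with probability $1-o(1)$.

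In the branching process, a wire entering at time at least $1$ has rank $0$ with probability at least an absolute constant $c_0\in(0,\frac12)$. The same holds for being a $0$-spreader. Now consider any recursive clause, and suppose that the property required of new wires has probability at least $c_0$ for all entry times at least $t$. A wire entering at time at least $t+v$ then has a Poisson number of qualifying gates, with mean at least $vc_0^2/16$. For a large constant $v$ this number is at least $16$ with probability at least $\frac12$, so the induction continues.

There are at most $r_*+\log M\le2\log M$ stages. If $C_1$ is large we may take $v=\log M$ at the last stage, which gives probability $1-o(1)$. ∎

For each good root, choose witnesses recursively by taking the latest qualifying gates. A good $j\in J$ thereby has $M$ wires of rank $r_*$ in generation $\log M$, its *seeds*. A good $i\in A$ has $M$ $0$-spreaders, its *carriers*. The targets of their witness gates are the *leaves* of $i$.

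The *free data* of $Z$ consist of

- the functions of all gates of generation greater than $\log M$ in the cones of the good roots in $J$;
- for each leaf, the bit saying whether its witness gate is an addition or has $h=0$.

All other information about $Z$ is the *skeleton*. Changing the free data changes neither the good roots nor the witnesses. So, given the skeleton, the free data are independent and uniform.

Run $Z$ on $X^\pi$. For a wire $b$ of a good cone, let $y_b$ be the value of row $b$ just before the time at which $b$ enters. For a root $j$ this is $(ZX^\pi)(j)$. We have
$$y_b=X^\pi(b)+\sum_{\text{inputs }(b,j,l,h)}h(y_j,y_l).\tag{2.4}$$

We attach a random set $I_b$ of $2^r$ wires to each witness wire $b$ of rank $r$. For $r=0$ let $I_b=\{b\}$. Otherwise choose one of its $16$ witness inputs $(b,j,l,h)$ uniformly, and let $I_b=I_j\cup I_l$ with $I_j,I_l$ independent. Call $X^\pi$ *separated* if, for every seed $b$, its restriction to the rows in $I_b$ has distinct columns with probability at least $\frac12$ over $I_b$. This property involves only the rows in the cones of good roots in $J$.

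The next proposition adapts the small-bias arguments for random formulas of Razborov [12] and Savický [13].

**Proposition 2.3.** *Fix the skeleton. If $X$ is generic, then $X^\pi$ is separated except with probability $(nk)^{-30}$. Given a separated $X^\pi$, the vectors $y_j$ for good $j\in J$ are independent, and*
$$\big|\mathbb E(-1)^{\chi\cdot y_j}\big|\le n^{-10}\qquad\text{for all }0\ne\chi\in\mathbb F_2^k.\tag{2.5}$$

*Proof.* Two columns of a generic matrix agree on $2^{r_*}$ uniformly chosen rows with probability at most $(7/8)^{200\Lambda}\le(nk)^{-38}$. The first claim follows from Markov's inequality and a union bound over pairs of columns and seeds.

Now fix $X^\pi$. Let $\mathcal A_I\subset\mathbb F_2^k$ be the space of Boolean functions of the rows in $I$, and let $\alpha_b(\chi)=\mathbb P(\chi\not\perp\mathcal A_{I_b})$. We show by induction on the rank that
$$\mathbb P(\chi\cdot y_b=1)\ge\alpha_b(\chi)/4\qquad\text{for all }\chi.\tag{2.6}$$

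The summands in (2.4) are independent. Given $y_j$ and $y_l$, the bit $\chi\cdot h(y_j,y_l)$ is linear in $h$, so it is either identically zero or uniform. It is uniform if $\chi\cdot\mathbf 1=1$ or $\chi\cdot(y_jy_l)=1$. Hence
$$0\le\mathbb E(-1)^{\chi\cdot h(y_j,y_l)}\le1-\mathbb P(\chi\cdot(y_jy_l)=1).\tag{2.7}$$
In rank $0$, if $\alpha_b(\chi)>0$ then $\chi\cdot\mathbf 1=1$ or $\chi\cdot X^\pi(b)=1$. In either case $\mathbb E(-1)^{\chi\cdot y_b}\le0$, which gives (2.6).

For the inductive step, let $f_j$ be a uniform element of $\mathcal A_{I_j}$. The hypothesis says that $\mathbb P(\chi'\cdot y_j=1)\ge\frac12\mathbb P(\chi'\cdot f_j=1)$ for all $\chi'$. Apply it to the two controls of a witness input in turn, each time conditioning on the other factor. This gives
$$\mathbb P(\chi\cdot(y_jy_l)=1)\ge\tfrac14\,\mathbb P(\chi\cdot(f_jf_l)=1)\ge\tfrac1{16}\,\mathbb P(\chi\not\perp\mathcal A_{I_j\cup I_l}).$$
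The last step holds because products span $\mathcal A_{I_j\cup I_l}$, and a nonzero bilinear form equals $1$ with probability at least $\frac14$. Summed over the $16$ witness inputs, the right side equals $\alpha_b(\chi)$. By (2.7),
$$\big|\mathbb E(-1)^{\chi\cdot y_b}\big|\le e^{-\alpha_b(\chi)}\le1-\alpha_b(\chi)/2,$$
which proves (2.6).

If the columns are distinct on $I$, then $\mathcal A_I=\mathbb F_2^k$. So for separated $X^\pi$ and $\chi\ne0$, every seed has bias at most $e^{-1/2}$. By (2.4), the value at a good root $j$ is the sum of the values at its $M$ seeds and one further term, all independent. Its bias is therefore at most $e^{-M/2}\le n^{-10}$. Different good roots use disjoint free data, so their values are independent. ∎

## 3. Proof of Theorem 1

We first pull the probe back through $Z$. For a good $i\in A$, let $\tau_i$ flip bit $i$ and put $\sigma_i=Z^{-1}\tau_iZ$. The gates outside the cone of $i$ cancel in this product, so the involution $\sigma_i$ reads and changes only wires of the cone.

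Follow backwards through $Z$ two strings whose outputs differ exactly in bit $i$. Since the cone is a tree, the difference on a wire is fixed once that wire enters. An addition attached to its first control copies the difference on that control to its target. Hence $\sigma_i$ flips every carrier of $i$. Moreover, a leaf is used by only one gate of the cone, so
$$\sigma_i(x)=\sigma_i^0(x)+u_i.\tag{3.1}$$
Here $\sigma_i^0$ is an involution, determined by the skeleton, which neither reads nor changes the leaves. Given the skeleton, $u_i$ is a uniform vector supported on the leaves of $i$.

Call a probe gate $g=(i,j,l,h)$ *good* if its target and its essential controls are good. Then $Z^{-1}gZ$ applies $\sigma_i$ to those columns where $h(y_j,y_l)$ equals $1$. This leaves the cones of the good roots in $J$ untouched, and so does not alter their values $y_j$. Consequently, if $g$ is a product of good gates and $a$ is a carrier of $i$, then
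$$(Z^{-1}gZX^\pi)(a)=X^\pi(a)+\sum_{\text{factors }(i,j,l,h)\text{ of }g}h(y_j,y_l).\tag{3.2}$$
This is the analogue of the Peres–Sly expansion of the last column.

We use two values of $M$. Let $M_1$ be the least power of $2$ which is at least $\Lambda^3$, let $w_1$ be the corresponding value of $w$, and set
$$\delta=\frac1{4w_1^4M_1}.$$
Let $M_2$ be the least power of $2$ which is at least $\Lambda^3/\delta$.

Start the walk from a fixed state. Call $x$ *heavy* at time $t$ if $\mathbb P(X_t=x)\ge2^{-(1-\delta)nk}$, and let $\beta_t$ be the probability that $X_t$ is heavy. The lower bound comes from counting circuits up to commutation; compare Christofides [4] for row operations.

**Proposition 3.1.** *Fix $0<\eta<1$. Uniformly in $n\le t\le(1-\eta)t_*$, both $\beta_t$ and the distance of $X_t$ from stationarity are $1-o(1)$.*

*Proof.* Divide the gates into consecutive blocks of length $\lfloor n/\log n\rfloor$, the last possibly shorter. A gate is *isolated* if it shares no wire with another gate of its block. This fails with probability $O(1/\log n)$.

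The order of the isolated gates is irrelevant, so a block can be described as follows. Give the set of targets of the isolated gates, using $O(n\log\log n/\log n)$ bits. For each such target give the function and the essential controls. Then list the other gates in full. By the law of large numbers and Markov's inequality, the total length is at most $(\frac32+o(1))t\log n$ with probability $1-o(1)$.

So with probability $1-o(1)$, $X_t$ lies in a fixed set of at most $2^{(1-\eta/2)nk}$ matrices. This set has stationary measure $o(1)$, and its non-heavy elements have total probability at most $2^{(\delta-\eta/2)nk}=o(1)$. ∎

We next show that this rate of entropy production is attained for as long as the walk is heavy.

**Proposition 3.2.** *Take $M=M_2$, and set $p=w^4$, $s=\lfloor n/(4w^7)\rfloor$ and $P=p\lfloor n/(2w^3)\rfloor$. Uniformly in $t\ge t_0$,*
$$H_{t+m}-H_t+P\Delta_{t+m}\ge P\Big(\tfrac32\beta_t\log s-o(\log n)\Big).$$

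*Proof.* Let $|A|=\lfloor n/(2w^3)\rfloor$, and let $J$ be the disjoint union of classes $J_r,J_r'$ of size $s$, for $1\le r\le p$. For each $i\in A$ and each $r$, the probe has one gate with target $i$, a uniform function, and controls uniform in $J_r$ and $J_r'$.

Let $\mathcal M$ be the list of essential controls and let $\mathcal F=(Z,\pi,\mathbf h)$. Given $\mathcal F$ and $\mathcal M$, the matrix $Y$ is a bijective image of $X$. So
$$H(Y\mid\mathcal F)-H_t=I(\mathcal M;Y\mid\mathcal F)=\tfrac32P\log s-H(\mathcal M\mid Y,\mathcal F).$$
By Proposition 2.1(a), it suffices to describe $\mathcal M$ to an observer who knows $(Y,\mathcal F)$ using on average $\frac32(1-\beta_t)P\log s+o(P\log n)$ bits.

First say whether $X$ is heavy. If it is not, send all of $\mathcal M$; this accounts for the main term. If it is, say which probe gates are good and send the controls of the others. By Proposition 2.2 this costs $o(P\log n)$ on average. The observer can now undo the gates which are not good and compute $Y'=Z^{-1}gZX^\pi$, where $g$ is the product of the good gates.

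Fix the skeleton and a good $i\in A$. We show that, when $X$ is heavy and outside an event of probability $o(1)$, a hint of $O(\Lambda)$ bits determines the essential controls of the good gates with target $i$. On the exceptional event we send them in full. Since $\Lambda=o(p)$, this will complete the proof.

*The hint.* Renumber the wires so that the cones of good roots in $J$ come first and those of good roots in $A$ come last. Let $Q$ be the set of $q$ such that wire $q+1$ is in no good cone, so $|Q|\ge n-n/w^2$. For $q\in Q$, the first $q$ rows of $Y'$ agree with those of $X^\pi$. Together with $Z$ they determine $y_j$ for all good $j\in J$.

For $a>q$, let $\nu_{q,a}$ be the conditional law of $X^\pi(a)$ given $\pi$ and the first $q$ rows of $X^\pi$. Call $a$ *$q$-predictable* if
$$\nu_{q,a}(X^\pi(a))\ge2^{-(1-\delta/2)k}.$$
Fix a heavy value $x$ of $X$. For every $\pi$, the product of $\nu_{q,q+1}(x^\pi(q+1))$ over $0\le q<n$ equals $\mathbb P(X=x)$. So $q+1$ is $q$-predictable for at least $\delta n/2$ values of $q$, and at least $\delta n/4$ of these lie in $Q$.

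Reveal $\pi(1),\pi(2),\dots$ in order. The fraction $\phi_q$ of wires $a>q$ which are $q$-predictable is determined by $\pi(1),\dots,\pi(q)$, and it is the conditional probability that $q+1$ is $q$-predictable. So the expected number of $q$ for which $\phi_q<\delta/\log n$ and $q+1$ is $q$-predictable is at most $\delta n/\log n$. By Markov's inequality, with probability at least $1-4/\log n$ some $q\in Q$ has $\phi_q\ge\delta/\log n$.

At the first such $q$, the images of the $M$ carriers of $i$ form a uniform sample of the unrevealed wires. So some carrier $a$ is $q$-predictable, except with probability $e^{-M\delta/\log n}=o(1)$. The hint consists of $q$, $a$ and the integer $0\le v\le(1-\delta/2)k$ for which
$$X^\pi(a)\in S:=\{z\in\mathbb F_2^k:\ 2^{-v-1}<\nu_{q,a}(z)\le2^{-v}\}.$$
The observer can compute $S$. Note that $|S|\le2^{1+(1-\delta/2)k}$ and $2^{-v}|S|\le2\nu_{q,a}(S)$.

*Decoding.* A *candidate* is a choice of good essential controls, from the appropriate classes, for the good gates with target $i$. It *passes* if adding the corresponding sum in (3.2) to $Y'(a)$ gives an element of $S$. The true candidate passes.

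By (2.2) and Proposition 2.3 we may assume that $X^\pi$ is separated. We bound the probability that a false candidate passes by a union bound over hints, without conditioning on heaviness. Fix $q\in Q$, a carrier $a$ and $0\le v\le(1-\delta/2)k$. Condition on $\pi$, the probe and the first $q$ rows of $X^\pi$. Then $X^\pi(a)$ has law $\nu=\nu_{q,a}$ and is independent of the $y_j$, which satisfy (2.5).

Consider a candidate which is wrong in $d\ge1$ gates. It passes when $X^\pi(a)+V\in S$, where $V$ is a sum of $d$ terms $h(y_j,y_l)+h(y_{j'},y_{l'})$. These terms are independent because the classes are disjoint. In each of them some essential control differs, say $j'\ne j$. The term then equals $\kappa y_{j'}$ plus a function of the other vectors, where $\kappa\in\{\mathbf 1,\,y_{l'},\,\mathbf 1+y_{l'}\}$. By (2.5), its bias against $\chi\neq0$ is at most
$$n^{-10}+\mathbb P(\chi\kappa=0)\le2n^{-10}+2^{-|\chi|}.$$
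So $|\mathbb E(-1)^{\chi\cdot V}|\le(3n^{-10})^d$ whenever $|\chi|>10\log n$.

Put $\hat S(\chi)=\sum_{z\in S}(-1)^{\chi\cdot z}$. Using Parseval's identity for these $\chi$, and $|\hat S(\chi)|\le|S|$ for the others, we get
$$\begin{aligned}\mathbb P\big(X^\pi(a)\in S,\ X^\pi(a)+V\in S\big)&\le2^{-v}\sum_{z\in S}\mathbb P(z+V\in S)\\&=2^{-v-k}\sum_\chi\hat S(\chi)^2\,\mathbb E(-1)^{\chi\cdot V}\\&\le2\nu(S)\Big[(3n^{-10})^d+(k+1)^{10\log n}\,2^{1-\delta k/2}\Big].\end{aligned}$$
At most $n^{3d}$ candidates are wrong in $d$ gates, and there are at most $n^{2p}$ candidates in all. The values $\nu(S)$ sum to at most $1$ over $v$, and there are at most $n^2$ pairs $(q,a)$. Since $\delta k\ge p\Lambda^3$ by (2.1), the total probability is $o(1)$. ∎

It remains to mix a law which has no very heavy points. Here we use a spanning argument, with a union bound over dual vectors as in [11].

**Proposition 3.3.** *Take $M=M_1$, and set $B=w^4$, $N=\lfloor n/(8w^7)\rfloor$ and $P=8NB^2$. Suppose that the walk, started from any law, satisfies*
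$$\max_x\mathbb P(X_t=x)\le2^{1-(1-\delta)nk},\qquad\mathbb P(X_t\text{ is not generic})\le2(nk)^{-10}.$$
*Then, for an absolute constant $c_1>0$,*
$$H_{t+m}-H_t+8P\Delta_{t+m}\ge\frac{c_1PM}{nk}\Big(D_t-\frac1n\Big).$$

*Proof.* Form $2N$ disjoint *clusters*, each with $2B$ roots in $A$ and $2B$ roots in $J$. For every $i\in A$ and $j\in J$ in the same cluster, the probe adds row $j$ to row $i$ with probability $\frac12$.

For an abelian group $\Gamma$ of permutations of matrices, write $G(\Gamma)=H(\gamma X)-H(X)$ with $\gamma$ uniform in $\Gamma$. Let $\Gamma$ be generated by the $P$ additions, conjugated by $Z$ and by the relabelling $\pi$ so that they act on $X$. By Proposition 2.1(b), the left side of the desired inequality is at least $\mathbb E\,G(\Gamma)$.

By Proposition 2.2 and Markov's inequality, with probability $1-o(1)$ there are $N$ clusters each having $B$ good roots in $A$ and $B$ good roots in $J$. Fix such a skeleton and retain only these roots. By (2.3) this can only lower $G(\Gamma)$.

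*Reduction to translations.* From now on regard $u_i$ as a vector supported on the image under $\pi$ of the leaves of $i$. Let $\Gamma'$ be obtained from $\Gamma$ by replacing the $u_i$ with independent copies $u_i'$. By (3.1), the groups $\Gamma$ and $\Gamma'$ commute, and the product of corresponding generators is $X\mapsto X+(u_i+u_i')y_j^{\mathsf T}$. Let $\Gamma^{\rm lin}$ be generated by the maps
$$X\mapsto X+u_iy_j^{\mathsf T}\qquad(i,j\text{ retained, in the same cluster}).$$
Since $(u_i+u_i')_i$ has the same law as $(u_i)_i$, (2.3) gives $\mathbb E\,G(\Gamma^{\rm lin})\le2\,\mathbb E\,G(\Gamma)$.

We now combine $K=\lceil768nk/(PM)\rceil$ copies of $\Gamma^{\rm lin}$. Fix a set $T_0$ of $\lfloor n/2\rfloor$ wires which contains the cones of the retained roots in $J$ and avoids those of the retained roots in $A$. Let $T$ be a uniform set of $\lfloor n/2\rfloor$ wires. Given $T$, let the copies have independent free data and independent uniform permutations mapping $T_0$ to $T$. Each copy then has the correct marginal law.

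All copies add functions of the rows in $T$ to the rows outside $T$, so they commute. By (2.3), the group $\Gamma^*$ which they generate satisfies
$$\mathbb E\,G(\Gamma^*)\le2K\,\mathbb E\,G(\Gamma).\tag{3.3}$$

Let $\xi$ be the restriction of $X$ to $T$, and let $\nu$ be the conditional law of the other rows given $\xi$. On these rows $\Gamma^*$ acts by translation by the span $U$ of the matrices $u_iy_j^{\mathsf T}$. Let $\nu_U$ be the convolution of $\nu$ with the uniform law on $U$, and let $D(\cdot)$ denote relative entropy with respect to the uniform law. Then
$$\mathbb E\,G(\Gamma^*)=\mathbb E\,D(\nu)-\mathbb E\,D(\nu_U).$$
By subadditivity of entropy, the relative entropies of two disjoint sets of rows sum to at most $D_t$. So that of $\xi$ is at most $D_t/2$ on average over $T$, and the chain rule gives $\mathbb E\,D(\nu)\ge D_t/2$. Since $K=O(nk/(PM))$, by (3.3) it is enough to prove
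$$\mathbb E\,D(\nu_U)\le\frac1{2n}.\tag{3.4}$$

*The vectors $u_i$.* Put $\ell_0=\lfloor n/(BM)\rfloor$ and $\theta=KNBM/(4n)$. Then $\ell_0\ge2\delta n$ and $\theta\ge24k/B$. Say that one of the $KN$ clusters *sees* a vector $z\in\mathbb F_2^{T^c}$ if $z\cdot u_i=1$ for one of its roots $i$. We claim that, except with probability $(nk)^{-10}$,
$$\text{every }z\ne0\text{ is seen by at least }\tfrac\theta2\min(|z|,\ell_0)\text{ clusters.}\tag{3.5}$$

Fix $z$, let $\ell=\min(|z|,\ell_0)$, and let $\mathcal N$ count the clusters which see $z$. The $BM$ leaves of a cluster meet the support of $z$ with probability at least $1-(1-\ell/n)^{BM}\ge BM\ell/(2n)$. Given the permutations, the clusters whose leaves meet the support see $z$ independently, each with probability at least $\frac12$.

The coordinates of a uniformly permuted vector are negatively associated [9]. In particular, for nonnegative decreasing functions of disjoint sets of coordinates, the mean of the product is at most the product of the means. It follows that $\mathbb Ee^{-\mathcal N}\le\exp(-(1-e^{-1})\theta\ell)$, and so $\mathbb P(\mathcal N<\theta\ell/2)\le e^{-\theta\ell/8}$. Thus (3.5) fails with probability at most
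$$\sum_{\ell=1}^{\ell_0}n^\ell e^{-\theta\ell/8}+2^ne^{-\theta\ell_0/8}.$$
Since $\theta\ge\Lambda^2BM$ by (2.1), this proves the claim.

*Dual vectors.* Consider the event that (3.5) holds, that $X^\pi$ is separated in every copy, and that the probability of $\xi$ is at least $2^{-\delta nk}$ times its uniform probability. Its complement has probability $O((nk)^{-10})$, and so contributes $O((nk)^{-9})$ to (3.4). On this event, condition on $T$, $\xi$, the permutations and the $u_i$. The $y_j$ are then independent and satisfy (2.5), and $\nu$ has density at most $2^{2\delta nk+1}$ with respect to the uniform law.

Let $\hat\nu(\chi)$ be the mean under $\nu$ of the character indexed by the matrix $\chi$. Jensen's inequality and Parseval's identity give
$$D(\nu_U)\le\log\Big(1+\sum_{\chi\ne0,\ \chi\perp U}\hat\nu(\chi)^2\Big),\qquad\sum_\chi\hat\nu(\chi)^2\le2^{2\delta nk+1}.$$

Suppose that $\chi$ has $\ell\ge1$ nonzero rows. A uniform linear combination of its columns has mean weight $\ell/2$, so some combination $z$ has $|z|\ge\ell/2$. Each cluster which sees $z$ has a root $i$ with $\chi^{\mathsf T}u_i\ne0$. If $\chi\perp U$, this vector is orthogonal to all $B$ vectors $y_j$ of the cluster, which has probability at most $2^{-B/2}$. By (3.5),
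$$\mathbb P(\chi\perp U)\le2^{-B\theta\min(\ell,\ell_0)/8}\le2^{-3k\min(\ell,\ell_0)}.$$
At most $(n2^k)^\ell$ matrices have $\ell$ nonzero rows. Treating $\ell\le\ell_0$ and $\ell>\ell_0$ separately, we obtain
$$\mathbb E\sum_{\chi\ne0,\ \chi\perp U}\hat\nu(\chi)^2\le\sum_{\ell\ge1}(n2^k)^\ell2^{-3k\ell}+2^{2\delta nk+1-3k\ell_0}=O(2^{-k}).$$
This proves (3.4). ∎

We can now prove both theorems.

*Proof of Theorems 1 and 2.* Proposition 3.1 gives $t_{\rm mix}(\varepsilon)\ge(1-o(1))t_*$ in both cases.

For the upper bounds, we first show that if $t_1\ge t_0$ and $\beta_{t_1}\le\frac12$, then
$$\text{the distance from stationarity at time }t_1+o(t_*)\text{ is at most }\beta_{t_1}+o(1).\tag{3.6}$$
Condition on $X_{t_1}$ not being heavy, which changes the law by $\beta_{t_1}$ in total variation. The transition matrix is doubly stochastic, so the largest point mass never increases. Together with (2.2), this shows that the conditioned walk satisfies the hypotheses of Proposition 3.3 at all times from $t_1$ on.

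Sum the conclusion of that proposition over $R$ consecutive times starting from some $t\ge t_1$. The left sides telescope to at most $(m+8P)D_t\le9PD_t$. Since the deficit is nonincreasing in time, the choice $R=\lceil18nk/(c_1M_1)\rceil$ gives
$$D_{t+R}\le\tfrac12D_t+\tfrac1n .$$
After $\lceil2\Lambda\rceil$ such rounds the deficit is at most $3/n$. This takes $O(nk/\Lambda^2)=o(t_*)$ steps, and Pinsker's inequality yields (3.6).

Now return to the unconditioned walk, and sum Proposition 3.2 over $t_0\le t<t_2$. The left sides telescope to at most $(m+P)nk$, and $m=o(P)$. Hence
$$\sum_{t_0\le t<t_2}\beta_t\le(1+o(1))\frac{\log n}{\log s}\,t_*+o(t_2).\tag{3.7}$$
By (2.1) we have $s\ge\sqrt n$ and $t_0=o(t_*)$. Taking $t_2=\lceil10t_*/\varepsilon\rceil$, we find $t_0\le t_1<t_2$ with $\beta_{t_1}\le\varepsilon/2$. Theorem 2 follows from (3.6).

Under the hypothesis of Theorem 1 we have $\Lambda=n^{o(1)}$, so $\log s=(1-o(1))\log n$. Fix $0<\eta<\min(\varepsilon,\frac12)$ and take $t_2=\lceil(1+\eta)t_*\rceil$. The right side of (3.7) is then $(1+o(1))t_*$. By Proposition 3.1, the times up to $(1-\eta^2)t_*$ contribute $(1-\eta^2-o(1))t_*$ to the left side. At least $\eta t_*$ times remain, so one of them has $\beta_{t_1}\le\eta+o(1)$. By (3.6),
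$$t_{\rm mix}(\varepsilon)\le(1+\eta+o(1))\,t_*.$$
Since $\eta$ can be taken arbitrarily small, Theorem 1 follows. ∎

## References

[1] C. Bordenave, P. Caputo and J. Salez, *Cutoff at the "entropic time" for sparse Markov chains*, Probability Theory and Related Fields 173 (2019).

[2] A. Brodsky and S. Hoory, *Simple permutations mix even better*, Random Structures & Algorithms 32 (2008). arXiv:math/0411098.

[3] C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan, *Incompressibility and spectral gaps of random circuits*, arXiv:2406.07478.

[4] D. Christofides, *The asymptotic complexity of matrix reduction over finite fields*, preprint (2014).

[5] F. Chung and R. Graham, *Stratified random walks on the n-cube*, Random Structures & Algorithms 11 (1997).

[6] W. T. Gowers, *An almost m-wise independent random permutation of the cube*, Combinatorics, Probability and Computing 5 (1996).

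[7] L. Gretta, W. He and A. Pelecanos, *More efficient k-wise independent permutations from random reversible circuits via log-Sobolev inequalities*, arXiv:2406.08499.

[8] S. Hoory, A. Magen, S. Myers and C. Rackoff, *Simple permutations mix well*, Theoretical Computer Science 348 (2005).

[9] K. Joag-Dev and F. Proschan, *Negative association of random variables with applications*, Annals of Statistics 11 (1983).

[10] V. A. Kaimanovich and A. M. Vershik, *Random walks on discrete groups: boundary and entropy*, Annals of Probability 11 (1983).

[11] Y. Peres and A. Sly, *Mixing of the upper triangular matrix walk*, arXiv:1105.4402.

[12] A. A. Razborov, *Bounded-depth formulae over {&, ⊕} and some combinatorial problems* (in Russian), Voprosy Kibernetiki (1988).

[13] P. Savický, *Random Boolean formulas representing any Boolean function with asymptotically equal probability*, Discrete Mathematics 83 (1990).
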